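\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\J}{\mathcal J}
\newcommand{\hJ}{\widehat{\mathcal J}}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\fW}{\mathfrak W}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sq}{\mathsf q}
\newcommand{\sS}{\mathsf S}
\newcommand{\sP}{\mathsf P}
\DeclareMathOperator{\QDM}{QDM}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\jk}{JK}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
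\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\title[Log CY surfaces and mirrors of quiver moduli]{Log Calabi-Yau surfaces and mirrors of quiver moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a mirror theorem for coprime Kronecker moduli spaces, and more generally for coprime moduli spaces of complete bipartite quivers, of even dimension. The mirror is a holomorphic symplectic integrable system: the relative compactified Jacobian of a linear system on a log Calabi-Yau surface, with one of its Hamiltonians as the potential. We show that its Brieskorn lattice is the full small quantum connection of the moduli space.

The critical points of the potential are the rational curves in the linear system. So the coprime GW/Kronecker correspondence is the equality of ranks in an instance of mirror symmetry.
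\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the relation between moduli of quiver representations and log Calabi-Yau surfaces. The GW/Kronecker correspondence \cite{gps,gp,rw} equates the Euler characteristic of a moduli space $\M$, attached to a complete bipartite quiver, with a count of rational curves on a log Calabi-Yau surface $Y$. Ontani and Stoppa \cite{os} showed that these numbers are also Jeffrey-Kirwan (JK) residues. They were guided by an analogy with the physical literature \cite{bc,ccp}, where generating functions of JK residues are governed by families of Calabi-Yau manifolds. They did not establish a direct link with those generating functions, which encode the quantum cohomology of $\M$ itself.

We provide such a link. We show that $\M$ is \emph{mirror} to a moduli space of sheaves on $Y$, in the sense that the whole quantum connection of $\M$ is a Gauss-Manin connection of that space.

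\subsection{Quivers}\label{QuiverIntro}
Let $Q$ be a quiver with a set of sources $I_1$, a set of sinks $I_2$, and $\kappa\geq1$ arrows from each source to each sink. For $\kappa=1$ these are the quivers $K(\ell_1,\ell_2)$ of \cite{rw,os}. With one source and one sink, $Q$ is the $\kappa$-Kronecker quiver. Fix a dimension vector $d$ with positive entries, and set
\[
a=\sum_{i\in I_1}d_i,\qquad b=\sum_{j\in I_2}d_j,\qquad n=\kappa ab .
\]
We assume that $a$ and $b$ are coprime, and we discard the trivial case $\kappa=\min(a,b)=1$. Let $\M$ be the moduli space of stable representations for the canonical stability, given by the determinant of the representation space. We assume that $\M$ is nonempty. Then it is a smooth projective Fano variety. Finally, we assume that its dimension is even:
\[
\dim\M=n+1-\sum_{v\in Q_0}d_v^2=2g .
\]
This fails only when $\kappa$ is even and $ab$ is odd. In particular it always holds for $K(\ell_1,\ell_2)$.

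Our parameter space is
\[
S=\Big\{q\in(\C^*)^{Q_0}:\ \prod_{i\in I_1}q_i^{d_i}=\prod_{j\in I_2}q_j^{d_j},\ \ q\text{ is injective on }I_1\text{ and on }I_2\Big\}.
\]
A curve in $\M$ has a degree $\gamma\in\Z^{Q_0}/\Z d$, given by the degrees of the tautological bundles. Its Novikov monomial is the function on $S$ defined by
\begin{equation}\label{Novikov}
\sq^\gamma=(-1)^{\sum_v(d_v-1)\gamma_v}\prod_{i\in I_1}q_i^{-\gamma_i}\prod_{j\in I_2}q_j^{\gamma_j}.
\end{equation}
A character $\xi$ of the gauge group gives both a divisor class on $\M$ and a vector field on $S$, with $\partial_\xi\sq^\gamma=(\xi\cdot\gamma)\sq^\gamma$. The \emph{quantum connection} is the module $\QDM(\M)=H^*(\M,\C)\otimes\OO_S[\hbar]$, with
\[
\hbar\nabla_\xi=\hbar\partial_\xi+\xi\star,\qquad
\hbar^2\nabla_\hbar=\hbar^2\partial_\hbar-c_1(\M)\star+\hbar\Gr .
\]
Here $\star$ is the small quantum product, and $\Gr$ is multiplication by $m$ on $H^{2m}$.

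On the mirror side one has a smooth affine morphism $Z\to S$, of relative dimension $m$, and a function $W$ on $Z$. Its \emph{Brieskorn lattice} is
\[
\cG(Z,W)=\Omega^m_{Z/S}[\hbar]\big/(\hbar\,d+dW\wedge)\,\Omega^{m-1}_{Z/S}[\hbar],
\]
with the Gauss-Manin connection obtained by differentiating the integrals $\int e^{W/\hbar}\omega$.

\subsection{Log CY surfaces}\label{SurfaceIntro}
By the parity assumption and the Chinese remainder theorem, we can choose $1<k<n$ with
\[
\gcd(k-1,n)=a,\qquad \gcd(k,n)=b .
\]
Let $\Gamma=\mu_n$ act on the coordinates $X_0,X_1,X_2$ with weights $0,k,k-1$. Consider the toric surface $\bar Y=\PP^2/\Gamma$. Its boundary $\bar D$ consists of the images $\bar D_i$ of the lines $L_i=\{X_i=0\}$. The functions
\[
y_1=(X_2/X_0)^{n/a},\qquad y_2=(-X_1/X_0)^{n/b}
\]
are coordinates on $\bar D_1$ and $\bar D_2$ respectively. For $q\in S$, let $Y_q$ be the blowup of $\bar Y$ at the points
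\[
p_i=\{y_1=q_i\}\in\bar D_1\quad(i\in I_1),\qquad p_j=\{y_2=q_j\}\in\bar D_2\quad(j\in I_2),
\]
and let $D=D_0+D_1+D_2$ be the proper transform of $\bar D$. Then $(Y_q,D)$ is a log Calabi-Yau surface. For $\kappa=1$ it is the surface which appears in the GW/Kronecker correspondence. Its singular points lie at the nodes of $D$ and will play no role.

Let $\Lambda$ be the set of $\Gamma$-invariant forms of degree $n$ of the shape
\begin{equation}\label{Curves}
F=X_1^n-X_2^n+W\,X_0X_1^{k-1}X_2^{n-k}+O(X_0^2),\qquad F(1,0,0)\neq0 .
\end{equation}
The monomial displayed is the only invariant one which is linear in $X_0$. Each $F$ defines a curve $C_F\subset\bar Y$, meeting $\bar D_0$ only at $p=[0:1:1]$. Up to sign, the coefficient $W=W(F)$ is the slope of $C_F$ at $p$.

Let $\Lambda_q\subset\Lambda$ be the affine space of curves having multiplicity $d_v$ at $p_v$ for all $v$. Their proper transforms in $Y_q$ lie in one class $\beta$, and they are integral curves of arithmetic genus $g$. Let
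\[
\J_q\longrightarrow\Lambda_q
\]
be the relative compactified Jacobian of these proper transforms. It parametrises rank one torsion-free sheaves $\cF$ with $\chi(\cF)=0$, and it is a smooth holomorphic symplectic variety of dimension $2g$. We write $\J_q^\circ$ for the open subset where $H^0(\cF)=0$, which is affine. These varieties form smooth families $\J^\circ\subset\J$ over $S$, and $W$ is a function on $\J$. We can now state our main result.

\begin{thm}\label{MainThm}
The pair $(\J,W)$ is a Landau-Ginzburg mirror of $\M$, in the following sense.
\begin{enumerate}
\item[$(i)$] There are a relative volume form $\Omega$ on $\J/S$ and an isomorphism of $\OO_S[\hbar]$-modules with connection
\[
\QDM(\M)\cong\cG(\J^\circ,W-c),\qquad 1\mapsto[\Omega].
\]
On each fibre, $\Omega$ is a constant multiple of the Liouville form. The function $c=c(q)$ is a Laurent polynomial, defined in \eqref{Shift}, which vanishes if $\kappa\geq2$.
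\item[$(ii)$] For all $q\in S$ and $\hbar\neq0$, the twisted de Rham cohomology $H^*(\J_q,W/\hbar)$ is concentrated in degree $2g$, and it restricts isomorphically to $H^*(\J_q^\circ,W/\hbar)$.
\end{enumerate}
\end{thm}

Let $R_q$ be the scheme of morphisms $f\colon(\PP^1,\infty)\to(Y_q,p)$ of class $\beta$ with $f^*D=\infty$, up to reparametrisation.

\begin{cor}\label{MainCor}
The following hold for all $q\in S$.
\begin{enumerate}
\item[$(i)$] The critical scheme of $W$ on $\J_q$ is $R_q$. It is finite, of length $\chi(\M)$. The eigenvalues of $c_1(\M)\star$ are the values of $W-c$ at these rational curves, counted with multiplicity.
\item[$(ii)$] The monodromy of $H^{2g}(\J_q,W/\hbar)$ around $\hbar=\infty$ is unipotent. The graded pieces of its weight filtration have dimensions $b_0(\M),b_2(\M),\dots,b_{4g}(\M)$.
\item[$(iii)$] For fixed $\hbar\neq0$, near $q$, the JK generating functions \eqref{JKSeries} span the space of periods $\int e^{W/\hbar}\Omega$ over rapid decay cycles in the fibres of $\J\to S$.
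\end{enumerate}
\end{cor}

The curves in $(i)$ are those counted in the GW/Kronecker correspondence, so $(i)$ explains that correspondence geometrically. Our proof does not use it, nor any wall-crossing formula for quiver invariants. Part $(ii)$ is the Hodge number prediction of \cite{kkp}, for the Hodge numbers defined by monodromy. Part $(iii)$ is the link with periods mentioned above.

\begin{exm}
Take $\kappa=3$ and $d=(2,3)$, so that $\M$ is the Kronecker sixfold with $\chi(\M)=13$. Choose $k=3$ and $q=(1,1)$, and put $X_0=1$, $A=X_1^2$, $B=X_2^3$. Then $\Lambda_q$ is the family of curves of geometric genus at most $3$ in $\C^2/\mu_3$ given by
\[
(A^3-1)^3-(B^3-1)^2+1+W\,AB^2(A^3+B^3-1)+c_2A^2B^4+c_3A^3B^3=0 .
\]
The mirror is the family of compactified Jacobians of their proper transforms, over the space with coordinates $(W,c_2,c_3)$.
\end{exm}

\begin{rmk}
Theorems of this strength are known for toric varieties \cite{giv,iri,rs}, and for Grassmannians and other homogeneous spaces \cite{mr,lt}. For general quiver moduli, the $J$-function is known \cite{webb,zhou}. Following Hori and Vafa \cite{hv,bck}, it is obtained by applying a Vandermonde differential operator to the periods of a toric mirror of larger dimension; see also the physical proposal \cite{gs}. Candidate Laurent polynomial mirrors of Kronecker moduli were obtained from toric degenerations in \cite{hk,kal}, where the equality of periods is conjectural. To our knowledge, Theorem \ref{MainThm} is the first to identify the full quantum connection of these spaces with that of a mirror of the same dimension. When $g=1$, the potential is an elliptic fibration, as for the del Pezzo mirrors of \cite{ako}.
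\end{rmk}

\begin{rmk}
The integrable systems themselves are of a known kind \cite{mukai,dm}. They are closely related to the dimer systems of \cite{gk,gi} and to their reductions \cite{bgms}. Spectral curves with a multiple point appear in Krichever's work on superperiodic difference operators \cite{kri}.
\end{rmk}

\begin{rmk}
A symplectic mirror must have even dimension, which is the reason for our parity assumption. We do not treat non-coprime dimension vectors or more general quivers.
\end{rmk}

\subsection{Outline of the proofs}
Both sides are compared with the mirror torus $\TT$ of the abelianised quiver. In Section \ref{JKSec} we deduce from known results that $\QDM(\M)$ is the anti-invariant part of the Brieskorn lattice of $\TT$.

In Section \ref{JacSec} we describe $\J_q$ by boundary conditions for sheaves on the fixed surface $\bar Y$. In Section \ref{CritSec} we compute the critical points. This gives the lower bound $\chi(\M)$ for the rank of $\cG(\J^\circ,W)$.

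In Section \ref{AbelianSec} we split each point $p_v$ into $d_v$ points. Using determinantal representations of plane curves, we show that the resulting moduli space contains $\TT$ as an open subset. The first key point is that the complement of $\TT$ carries no twisted cohomology.

In Section \ref{CollisionSec} we let the points collide again. The dimension of the moduli space drops in this limit, but it stays constant if we frame the sheaves along the boundary. The second key point is that a period of the special fibre then extends to an anti-invariant formal solution of the toric system, and is determined by it. This step is modelled on Harish-Chandra's limit formula for orbital integrals. It gives the comparison map and the matching upper bound. The proofs are completed in Section \ref{CompletionSec}. The facts we need on twisted de Rham cohomology are collected in Appendix \ref{App}.

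\section{JK residues and the quantum connection}\label{JKSec}

Let $Q'$ be the quiver with $a$ sources, $b$ sinks, and $\kappa$ arrows from each source to each sink. We regard $d_v$ of its vertices as lying over $v\in Q_0$. These are permuted by the Weyl group $\fW=\prod_vS_{d_v}$.

Let $\C[u]$ be the polynomial ring in the differences of variables $u_s$, $s\in Q'_0$. An arrow $r$ has weight $\rho_r=u_{\mathrm{head}(r)}-u_{\mathrm{tail}(r)}$. Let $\Delta=\prod(u_s-u_{s'})$, the product over pairs $s<s'$ lying over the same vertex. Its degree is $N=\sum_v\binom{d_v}2$.

Let $X$ be the moduli space of abelian representations of $Q'$, for the stability $\sum_r\rho_r$. By coprimality it is a smooth projective toric variety, of dimension $2g+2N$. No arrow belongs to every stable spanning tree. Otherwise, by symmetry, $Q'$ would be a tree, which is the case we discarded. So the $\rho_r$ are the classes of the toric divisors, and $X$ is Fano. By \cite{es}, the ring $\C[u]^\fW$ surjects onto $H^*(\M)$, and $f\mapsto f\Delta$ induces an isomorphism
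\begin{equation}\label{ES}
H^*(\M)\cong H^*(X)^{\mathrm{sgn}}
\end{equation}
onto the anti-invariant classes.

The mirror of $X$ is the function $W=\sum_rx_r$ on the torus $\TT=(\C^*)^n$, fibred over
\[
T=\Big\{t\in(\C^*)^{Q_0'}:\prod_{\text{sources}}t_s=\prod_{\text{sinks}}t_s\Big\}
\qquad\text{by}\qquad t_s=\prod_{r\ni s}x_r .
\]
The Novikov monomials of $X$ are $t^\gamma=\prod_st_s^{\pm\gamma_s}$, with the minus sign at sources. We embed $S$ in $T$ by setting $t_s=q_v$ for $s$ over $v$. Let $\Omega_\TT$ be the invariant relative volume form, and let $\cA=\cG(\TT,W)$. We use the toric mirror theorem in the following form.

\begin{thm}[\cite{giv,iri,rs}]\label{Toric}
There is an isomorphism of $\cA$ with the quantum connection $H^*(X)\otimes\OO_T[\hbar]$, sending $[\Omega_\TT]$ to $1$. For all $t$ and all $\hbar\ne0$, the cohomology $H^*(\TT_t,W/\hbar)$ is concentrated in degree $\dim X$.
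\end{thm}

For $f\in\C[u]$, write $f(\hat u)$ for the operator obtained by replacing each linear form $\xi$ with $\hbar\nabla_\xi$. For example, $\rho_r(\hat u)[\Omega_\TT]=[x_r\Omega_\TT]$. The class $f(\hat u)1$ is homogeneous, and equals $f$ modulo Novikov monomials of positive degree. So these classes generate $\cA$ over $\OO_T[\hbar]$.

The group $\fW$ acts on $X$, and so on $\cA$, fixing $[\Omega_\TT]$. Define
\[
\cQ=(\cA|_S)^{\mathrm{sgn}},
\]
with $\nabla_\hbar$ replaced by $\nabla_\hbar-N/\hbar$. By \eqref{ES}, this is a free $\OO_S[\hbar]$-module of rank $\chi(\M)$. It has a basis $(f\Delta)(\hat u)[\Omega_\TT]$, where $f$ runs over homogeneous lifts to $\C[u]^\fW$ of a basis of $H^*(\M)$.

For $X$ or $\M$, let $\sS$ be the usual two-point operator, defined by
\[
\int\alpha'\cup\sS(\alpha)=\int\alpha'\cup\alpha+\sum_{\gamma\neq0}\sq^\gamma\Big\langle\frac{\alpha'}{\hbar-\psi},\alpha\Big\rangle_{0,2,\gamma},
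\]
with $t^\gamma$ in place of $\sq^\gamma$ in the case of $X$. It is invertible and homogeneous, and it transforms $\hbar\nabla_\xi$ into $\hbar\partial_\xi+\xi\cup$. By \cite{giv},
\[
\sS_X(1)=\sum_\gamma t^\gamma I_\gamma,\qquad
I_\gamma=\prod_r\frac{\prod_{m\leq0}(\rho_r+m\hbar)}{\prod_{m\leq\rho_r\cdot\gamma}(\rho_r+m\hbar)},
\]
where $\gamma$ runs over effective classes. For $f\in\C[u]^\fW$, we use \eqref{ES} to define a series $I_f$ with values in $H^*(\M)$ by
\begin{equation}\label{If}
\Delta\cdot I_f=\sS_X\big((f\Delta)(\hat u)1\big)\big|_S=\sum_\gamma t^\gamma\,(f\Delta)(u+\hbar\gamma)\,I_\gamma\Big|_S .
\end{equation}
The series $I_1$ is homogeneous of degree zero, and nontrivial Novikov monomials have positive degree. So
\begin{equation}\label{Shift}
I_1=1+c(q)/\hbar+O(\hbar^{-2}),
\end{equation}
where $c(q)$ is a scalar combination of monomials of degree one. All degrees are divisible by $\kappa$, so $c=0$ if $\kappa\geq2$.

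Integration over $X$ is a JK residue at the origin \cite{sv}. The components of $I_1$ are therefore encoded by the JK generating functions
\begin{equation}\label{JKSeries}
\mathrm Z_\alpha=\sum_\gamma\jk\Big(t^{\gamma+u/\hbar}\,\frac{\alpha(u)\,\Delta(u)\,\Delta(u+\hbar\gamma)\,I_\gamma}{\prod_r\rho_r}\Big)\Big|_S,\qquad\alpha\in\C[u]^\fW .
\end{equation}
These series converge, because $X$ is Fano.

\begin{prop}\label{Aside}
There is an isomorphism from $\cQ$ to $\QDM(\M)$, endowed with the connection $\nabla+d(c/\hbar)$, which sends $\Delta(\hat u)[\Omega_\TT]$ to $1$.
\end{prop}

\begin{proof}
We combine three facts from quasimap theory.

First, $I_f$ is the localisation contribution of the quasimaps $\PP^1\to\M$ whose degree is concentrated at $0$, with the class $f$ inserted at $0$. This is Webb's formula \cite[Theorem 1.1.1 and Section 6]{webb} for the big $I$-function of \cite{ck2}, taken to first order. Her product over the roots equals $\Delta(u+\hbar\gamma)/\Delta(u)$ times the sign in \eqref{Novikov}.

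Second, let $\sS^{0+}$ be the two-point operator for stable quasimaps. Then
\begin{equation}\label{Capping}
I_f=\sS^{0+}(\hat f),\qquad\text{with }\hat f\in H^*(\M)[\hbar][[\sq]]\text{ and }\hat f=f+O(\sq).
\end{equation}
For $f=1$ this is \cite[Theorem 5.4.1]{ck1}, and the same argument applies in general. Namely, take the graph space of \cite{ck2} with an ordinary marking constrained to lie over $\infty$, and a marking of weight $0+$, carrying $f$, constrained to lie over $0$. Pushing forward by evaluation at the ordinary marking gives a class $\hat f$. It has no poles in $\hbar$, by properness. Localisation gives $\hat f=\sS^{0+}(-\hbar)^*I_f$. Finally $\sS^{0+}(-\hbar)^*$ is the inverse of $\sS^{0+}(\hbar)$, by \cite[Proposition 5.3.1]{ck1}.

Third, by the wall-crossing theorem of \cite{zhou}, genus zero quasimap invariants with at least two markings are Gromov-Witten invariants with additional insertions of $[\hbar I_1-\hbar]_+$. By \eqref{Shift} this class is $c\cdot1$. So the string equation gives $\sS^{0+}=e^{c/\hbar}\sS_\M$.

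It follows that the map $e^{-c/\hbar}\sS_\M^{-1}\Delta^{-1}\sS_X$ sends $(f\Delta)(\hat u)1$ to $\hat f$. By homogeneity, $\hat f$ is polynomial in $\sq$, and differs from $f$ by terms of lower cohomological degree. So this map takes a basis of $\cQ$ to a basis of $\QDM(\M)$. It is compatible with the connections along $S$, by the property of the operators $\sS$. It is also compatible with $\nabla_\hbar$, since $\hbar\nabla_\hbar+\nabla_{c_1}$ is the degree operator on both sides.
\end{proof}

\section{Recollections on compactified Jacobians}\label{JacSec}

The generic stabilisers of $L_0,L_1,L_2$ are $1,\mu_a,\mu_b$ respectively. For $F\in\Lambda$, the curve $C_F$ avoids the torus fixed points of $\bar Y$, and
\[
C_F^2=n,\qquad C_F\cdot\bar D_0=1,\qquad C_F\cdot\bar D_1=a,\qquad C_F\cdot\bar D_2=b .
\]
Every component of $C_F$ meets $\bar D_0$, so $C_F$ is integral. Local coordinates on $\bar Y$ at $p$ are
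\[
\zeta=X_0X_1^{k-1}X_2^{-k},\qquad w=(X_1/X_2)^n .
\]
In these coordinates, $C_F$ has equation $w-1+W\zeta+O(\zeta^2)=0$.

Let $\fJ\to\Lambda$ be the relative compactified Jacobian of the curves $C_F$, parametrising sheaves with $\chi=0$, trivialised at $p$. It is projective, with integral fibres \cite{ak,aik}. Through the Fitting support, we also regard it as a moduli space of sheaves on $\bar Y$. The theta divisor $\Theta=\{H^0\neq0\}$ is ample on the fibres \cite{sou}, so its complement is affine. For any space mapping to $\fJ$, a superscript $\circ$ denotes the complement of the preimage of $\Theta$.

A sheaf $\cF\in\fJ$ gives vector spaces $V_i=H^0(\cF|_{\bar D_i})$, $i=1,2$, of dimensions $a$ and $b$, with automorphisms $y_1$ and $y_2$. Their characteristic polynomials are the restrictions of $F$ to $L_1$ and $L_2$, up to sign. Comparing constant terms, and using that $n+a+b$ is odd, we find $\det y_1=\det y_2$. Let $G=\GL_a\times\GL_b$, and let $\fJ^{\mathrm{fr}}\to\fJ$ be the $G$-torsor of bases of $V_1$ and $V_2$. We obtain an equivariant morphism
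\[
\mu=(y_1,y_2)\colon\fJ^{\mathrm{fr}}\longrightarrow G_1=\{(y_1,y_2)\in G:\det y_1=\det y_2\}.
\]
We identify $T$ with the diagonal torus of $G_1$.

\begin{lem}\label{Smooth}
The morphism $\mu$ is smooth, of relative dimension $n+1$.
\end{lem}

\begin{proof}
Allow the point $C_F\cap\bar D_0$ to move, with coordinate $w\in\C^*$. By Serre duality,
\[
\Ext^2(\cF,\cF)=\Hom(\cF,\cF(-\bar D))^*=0,\qquad
\Ext^2(\cF,\cF(-\bar D))=\Hom(\cF,\cF)^*=\C .
\]
So the larger moduli space is smooth, of dimension $C_F^2+1=n+1$. Its space of bases maps to $G\times\C^*$. The cokernel of the differential is the cokernel of
\[
\Ext^1(\cF,\cF)\to\Ext^1(\cF,\cF|_{\bar D})=\Ext^1_{\bar D}(\cF|_{\bar D},\cF|_{\bar D}),
\]
which has dimension one. The image lies in the smooth hypersurface $\det y_2=w\det y_1$, so the map to this hypersurface is smooth. Now restrict to $w=1$.
\end{proof}

For $t\in T$, let $G_t\subset G$ be its centraliser, and set $\J_t=\mu^{-1}(t)/G_t$. For $q\in S$, the centraliser is $L=\prod_v\GL_{d_v}$.

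\begin{lem}\label{Blowup}
For $q\in S$, the quotient $\mu^{-1}(q)/L$ is the relative compactified Jacobian $\J_q$ of Section \ref{SurfaceIntro}. For every $t\in T$, invertible functions on $\J_t$ are constant.
\end{lem}

\begin{proof}
Let $\xi$ be a local equation of $\bar D$ at $p_v$, and extend the boundary coordinate to a local function $y$. The quotient parametrises the sheaves for which $\cF/\xi\cF$ has length $d_v$ at $p_v$ and is killed by $y-q_v$.

Since $\xi$ is injective on $\cF$, the last condition says that $(y-q_v)/\xi$ acts on $\cF$. Equivalently, $\cF$ is the direct image of a sheaf on $Y_q$ with support disjoint from $D_1\cup D_2$. This equivalence also holds in flat families. The support then meets the exceptional curve over $p_v$ with multiplicity $d_v$, so it belongs to $\Lambda_q$.

The same argument applies to any $t$, with $d$ replaced by the multiplicities of the entries of $t$. So $\J_t$ is smooth, and is projective with connected fibres over an affine space. This proves the second claim.
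\end{proof}

Thus $\J=\mu^{-1}(S)/L$ is smooth over $S$, of relative dimension $2g$. Adjunction shows that curves of class $\beta$ have arithmetic genus $g$.

We recall the symplectic structure \cite{mukai}, \cite[Section 8]{dm}. Blow up $p$ as well, and remove the proper transform of $D$. The toric $2$-form extends to a symplectic form on the resulting surface, and the curves $C\in\Lambda_q$ lift to compact curves in it. So $\J_q$ is a moduli space of sheaves on a symplectic surface, and carries the Mukai form. The Poincar\'e residue identifies $T_C\Lambda_q$ with $H^0(\omega_C)$.

The Hamiltonian vector field of a function on $\Lambda_q$ is the infinitesimal action of its differential, which lies in $H^0(\omega_C)^*=H^1(\OO_C)=\operatorname{Lie}\operatorname{Pic}C$. This is standard for smooth $C$, and it extends to all $C$ by continuity. (For $g\geq1$, the sheaf $\omega_C$ is globally generated, so the general $C$ is smooth by Bertini's theorem.)

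The differential corresponding to a variation $\dot F$ is, up to a fixed nonzero constant, $(\dot W+O(\zeta))\,d\zeta$ near $p$. So $dW$ is evaluation at $p$. Up to a constant, \emph{the Hamiltonian vector field of $W$ is the action of the class $\eta\in H^1(\OO_C)$ given by the coboundary of the principal part $1/\zeta$.}

\section{Critical points and rational curves}\label{CritSec}

\begin{prop}\label{Crit}
The relative critical scheme of $W$ on $\J/S$ is finite over $S$ and lies in $\J^\circ$. Its fibre over $q$ is $R_q$, embedded by $f\mapsto f_*\OO(-1)$, and it has length at least $\chi(\M)$.
\end{prop}

\begin{proof}
Let $\cF$ be a point of $\J$ with values in a ring $A$. It lies in the critical scheme if and only if the first order deformation of $\cF$ defined by $\eta$ is trivial. This means that $\eta$ maps to zero in $H^1(\mathcal End\,\cF)$. Equivalently, $\cF|_{C\setminus p}$ has an endomorphism $z$ with principal part $1/\zeta$ at $p$. Such a $z$ is unique up to adding an element of $A$.

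Suppose that $z$ exists. At a geometric point, multiplication by $z$ shows that
\[
h^0(\cF(ep))-h^0(\cF((e-1)p))\in\{0,1\}
\]
is nondecreasing in $e$. Since $h^0(\cF(ep))=e$ for large $e$, we get $h^0(\cF)=0$.

Hence $H^0(\cF(p))$ is generated by one section $\psi$, and $H^0(C\setminus p,\cF)=A[z]\psi$ is a free $A[z]$-module. Functions on $C\setminus p$ commute with $z$, so they act by elements of $A[z]$. This defines a morphism $f\colon\PP^1_A\to C$, which is an isomorphism near $p$, with $\cF=f_*\OO(-1)$. Conversely, any sheaf of this form has an endomorphism $z$. This identifies the critical scheme with the scheme of rational curves.

We now write equations for it. Let $\sP_1,\sP_2\in A[z]$ be the monic polynomials defining $f^*\bar D_1$ and $f^*\bar D_2$. Set $X_0=1$. An invariant Laurent monomial has the form $X_1^{ai}X_2^{bj}$. Its pullback by $f$ has the same divisor as $\sP_1^i\sP_2^j$. The two are equal, because the invariant monomials are generated by $w$ and $\zeta$, and $w=z\zeta=1$ at $p$.

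We have $V_i=A[z]/\sP_i$. So the boundary conditions say that $\sP_1=\prod_{I_1}P_i$ and $\sP_2=\prod_{I_2}P_j$, where $P_v$ is monic of degree $d_v$, and
\begin{equation}\label{Bethe}
P_i\ \big|\ \sP_2^\kappa-q_i\quad(i\in I_1),\qquad
P_j\ \big|\ (-1)^{\kappa a}\sP_1^\kappa-q_j\quad(j\in I_2).
\end{equation}
Conversely, \eqref{Bethe} forces $\sP_1$ and $\sP_2$ to be coprime, and the same formulae define a morphism $f$. Write $P_v=\prod_{s\text{ over }v}(z+u_s)$, and normalise $z$ by $\sum_su_s=0$. Then $\OO(R_q)$ is the quotient of $\C[u]^\fW$ by the coefficients of the remainders in \eqref{Bethe}.

Evaluating these remainders at $z=-u_s$ gives the Bethe equations of the quiver,
\begin{equation}\label{Roots}
\prod_{r\ni s}\rho_r(u)=t_s .
\end{equation}
A solution of \eqref{Roots} gives a critical point $x_r=\rho_r(u)$ of $W$ on $\TT_t$. The latter critical scheme is $\operatorname{Spec}\cA/\hbar\cA$, which is finite over $T$. This proves finiteness over $S$.

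The equations \eqref{Roots} hold in the Jacobi ring $\cA_q/\hbar\cA_q$. So in this ring the remainder attached to $v$, which has degree less than $d_v$, vanishes at the $d_v$ elements $-u_s$. By Cramer's rule, its coefficients are killed by $\Delta$. Therefore multiplication by $\Delta$ induces a map
\[
\OO(R_q)\to(\cA_q/\hbar\cA_q)^{\mathrm{sgn}} .
\]
It is surjective, and the target has dimension $\chi(\M)$.
\end{proof}

In particular, $\J_q$ is nonempty.

\section{Abelianisation}\label{AbelianSec}

Let $B\subset G$ be the upper triangular subgroup, and set
\[
\hJ=\mu^{-1}(B\cap G_1)/B\longrightarrow T .
\]
This is a smooth family. For regular $t$, that is, when $G_t$ is a torus, its fibre is $\J_t$. A point of $\hJ$ is a sheaf $\cF\in\fJ$, together with refinements of the inclusions $\cF(-\bar D_i)\subset\cF$, $i=1,2$, to chains with steps of length one.

Away from the torus fixed points, $[\PP^2/\Gamma]$ is the root stack of $\bar Y$ of orders $a$ and $b$ along $\bar D_1$ and $\bar D_2$. Parabolic sheaves are equivalent to sheaves on the root stack \cite{bv}. So $\hJ$ is also the moduli space of $\Gamma$-equivariant sheaves $\cE$ on $\PP^2$ with the following properties.
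\begin{enumerate}
\item[(a)] $\cE$ is a pure sheaf of generic rank one on a plane curve $V(F)$, with $F\in\Lambda$.
\item[(b)] Each character of $\mu_a$ occurs in $\cE|_{L_1}$ along a single $\Gamma$-orbit, with length one at each point. The same holds for $\mu_b$ and $L_2$.
\item[(c)] For each equivariant line bundle $\cL$, the invariant part of $H^*(\cE\otimes\cL)$ has Euler characteristic $\deg\cL$.
\end{enumerate}
The orbits in (b) are the entries of $t$. So fixing $t$ is the same as fixing the restriction of $\cE$ to the triangle
\[
\sigma:=X_0X_1X_2=0 .
\]
The sheaf $\cF$ is the invariant direct image of $\cE$.

\begin{lem}\label{Chart}
The open subset of $\hJ$ where $H^0(\PP^2,\cE)=0$ is isomorphic to $\TT$, compatibly with the maps to $T$ and with the functions $W$.
\end{lem}

\begin{proof}
On this subset $H^0(\cE)=H^1(\cE)=0$. So $\cE$ has a linear resolution
\[
0\to\OO(-2)\otimes V'\xrightarrow{\ K\ }\OO(-1)\otimes V\to\cE\to0,\qquad V=H^0(\cE(1)),
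\]
with $\det K$ proportional to $F$; see \cite{beau}. This is the Beilinson resolution, so it is equivariant and exists in families.

By (c), $V$ is the regular representation of $\Gamma$. Since $\det K|_{L_0}$ is proportional to $X_1^n-X_2^n$, the coefficient of $X_1$ in $K$ is invertible, and we use it to identify $V'$ with $V$. Choose eigenvectors $e_r\in V$, $r\in\Z/n$. By equivariance, the coefficients of $X_2$ and $X_0$ shift the index $r$ by $1$ and by $k$ respectively. After rescaling the $e_r$, uniquely up to a common factor, we obtain
\[
Ke_r=X_1e_r-X_2e_{r+1}+x_rX_0e_{r+k}.
\]
This is the Kasteleyn matrix of a hexagonal dimer model on the torus. Since $\det K(1,0,0)=\pm\prod x_r$, we have $x\in(\C^*)^n$.

Conversely, take any $x\in(\C^*)^n$. On $L_1$ the relations are $X_2e_{r+1}=x_rX_0e_{r+k}$. They split into $a$ cycles, according to the class $s$ of $r$ modulo $a$. The cokernel of the $s$-th cycle is the reduced orbit $y_1=\prod_{r\equiv s}x_r$. In the same way, on $L_2$ we find the orbits $y_2=\prod_{r\equiv s}x_r$, for the classes $s$ modulo $b$. So the cokernel of $K$ satisfies (a), (b) and (c). Its image in $T$ is as in Section \ref{JKSec}, if we label $Q'$ so that the arrow $r$ joins the source $r\bmod a$ to the sink $r\bmod b$.

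Finally, let $E$ be the cyclic shift $e_r\mapsto e_{r+1}$. The adjugate of $X_1-X_2E$ is $\sum_{j=0}^{n-1}X_1^{n-1-j}X_2^jE^j$. So the term of $\det K$ which is linear in $X_0$ is $(\sum_rx_r)X_0X_1^{k-1}X_2^{n-k}$.
\end{proof}

\begin{lem}\label{Volume}
The form $\Omega_\TT$ extends to a nowhere vanishing relative volume form $\widehat\Omega$ on $\hJ/T$.
\end{lem}

\begin{proof}
The relative tangent space consists of the equivariant deformations of $\cE$ which are trivial on $\sigma=0$. So it is the image of
\[
\sigma\colon\Ext^1(\cE,\cE\otimes K_{\PP^2})^\Gamma\to\Ext^1(\cE,\cE)^\Gamma .
\]
The source is dual to the target, and the map is skew-symmetric \cite{bot}. So it defines a nondegenerate bivector on its image. This gives a relative volume form on $\hJ$.

On $\TT$, the ratio of this form to $\Omega_\TT$ is invertible, so it is a constant times a monomial in the $x_r$. The bivector is preserved by twisting $\cE$ with a character of $\Gamma$, which permutes the $x_r$ cyclically. It is also preserved by rescaling $X_0$, which rescales all the $x_r$. Both operations preserve $\Omega_\TT$ up to sign. So the exponents of the monomial are all equal, and their sum is zero. The ratio is therefore constant.
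\end{proof}

The main result of this Section is the following.

\begin{prop}\label{Acyclic}
For all $t\in T$ and $\hbar\neq0$, the restriction maps
\[
H^*(\hJ_t,W/\hbar)\to H^*(\hJ_t^\circ,W/\hbar)\to H^*(\TT_t,W/\hbar)
\]
are isomorphisms.
\end{prop}

\begin{proof}
Call a variety $\Sigma$ over $\Lambda$ \emph{negligible} if $H^*_c(\Sigma\cap\{\operatorname{Re}(W/\hbar)\geq\lambda\})=0$ for all real $\lambda$. Stratify $\hJ_t$ according to the function
\[
\cL\mapsto\dim H^0(\cE\otimes\cL)^\Gamma
\]
on equivariant line bundles. By semicontinuity, there are finitely many strata, and they are locally closed. The torus $\TT_t$ is a stratum, and $\hJ^\circ_t$ is a union of strata. By (A1) in Appendix \ref{App}, it is enough to show that every stratum $\Sigma\neq\TT_t$ is negligible.

\emph{Step 1: choice of a twist.} Write $h^i$ for the dimension of the invariant part of $H^i$. On $\Sigma$ there is a line bundle $\cL_0$ of degree zero with $h^0(\cE\otimes\cL_0)=h^1(\cE\otimes\cL_0)>0$. The curve $V(F)$ meets $L_0$ transversally, in one free orbit. So, in passing from $\cL_0((e-1)L_0)$ to $\cL_0(eL_0)$, either $h^0$ increases by one or $h^1$ decreases by one.

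The first alternative occurs for some $e\leq0$, and the second for some $e\geq1$. Hence there is an $e$ for which the first occurs at $e$ and the second at $e+1$. Put $\cL=\cL_0(eL_0)$. Using Serre duality, we see that each $\cE\in\Sigma$ admits invariant morphisms
\[
\OO_{V(F)}\xrightarrow{\ s\ }\cE\otimes\cL\xrightarrow{\ s'\ }\omega_{V(F)},
\]
both of which are isomorphisms along $L_0$.

Let $\Sigma^+$ be the space of pairs $(\cE,s')$, with $s'$ taken up to scale. It is a bundle of affine spaces over $\Sigma$. So it suffices to show that $\Sigma^+$ is negligible.

\emph{Step 2: a map to the Hilbert scheme.} Every component of $V(F)$ meets $L_0$, so $s'$ is injective. Its image is $I_\Xi\,\omega_{V(F)}$ for a finite invariant subscheme $\Xi\subset V(F)$. We obtain an exact sequence
\begin{equation}\label{Liaison}
0\to K_{\PP^2}\xrightarrow{\ F\ }I_\Xi\otimes K_{\PP^2}(n)\to\cE\otimes\cL\to0 .
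\end{equation}
The pairs $(\cE,s')$ and $(\Xi,F)$ determine each other, also in families. By base change for cohomology with compact supports, it suffices to show that each nonempty fibre of the morphism $(\cE,s')\mapsto\Xi$ is negligible.

\emph{Step 3: an additive action on the fibres.} Fix $\Xi$, and choose one point of its fibre. Since $H^1(K_{\PP^2})=0$, the section $s$ lifts to a form $P$ of degree $n-3$. This form vanishes on $\Xi$ but not identically on $L_0$, and $\sigma P$ is invariant. So the term of $\sigma P$ which is linear in $X_0$ is nonzero. After rescaling $P$, we have
\[
W(F+\tau\sigma P)=W(F)+\tau .
\]

We claim that the fibre over $\Xi$ is stable under $F\mapsto F+\tau\sigma P$. Indeed, \eqref{Liaison} defines a pure sheaf for each $\tau$. Its restriction to $\sigma=0$ is a twist of $I_\Xi/(F,\sigma I_\Xi)$, which does not depend on $\tau$, since $P\in I_\Xi$. Moreover, \eqref{Liaison} shows that the Euler characteristics of its twists depend only on $\Xi$. So do the numbers $h^0$, because line bundles on $\PP^2$ have no $H^1$. Thus the sheaf stays in $\Sigma$.

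The fibre is therefore a product $Z\times\C$, with $W$ the second projection. A closed half-plane has no cohomology with compact supports, so the fibre is negligible.
\end{proof}

\begin{cor}\label{Bundle}
Theorem \ref{MainThm} $(ii)$ holds, and $\cG(\J^\circ,W)[\hbar^{-1}]$ is a vector bundle on $S\times\C^*$.
\end{cor}

\begin{proof}
We use a standard argument from Springer theory. Consider the projective morphism $\pi\colon\hJ|_S\to\fJ\times S$. The preimage of the closed subvariety $\J$ is
\[
\mathcal P=\mu^{-1}(S)/(B\cap L).
\]
It is a bundle over $\J$, whose fibre is the flag variety of $L$, of dimension $N$. By Lemma \ref{Smooth}, its normal bundle in $\hJ|_S$ is associated with the nilradical of $\operatorname{Lie}(B\cap L)$. This restricts to the cotangent bundle on each flag variety.

Pullback to $\mathcal P$ followed by the Gysin map, and restriction to $\mathcal P$ followed by integration over the fibres, give morphisms
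\[
\C_\J[-2N]\to R\pi_*\C\to\C_\J[-2N].
\]
By the self-intersection formula, their composition is $(-1)^N|\fW|\neq0$. So $\C_\J[-2N]$ is a direct summand of $R\pi_*\C$. The same holds for the corresponding $\cD$-modules.

Twist by $e^{W/\hbar}$ and push forward to $S\times\C^*$. We find that the Gauss-Manin complex of $\J$, shifted by $2N$, is a direct summand of that of $\hJ|_S$. This decomposition is compatible with removing $\Theta$. By Proposition \ref{Acyclic} and Theorem \ref{Toric}, the Gauss-Manin complexes of $\hJ|_S$ and $\hJ^\circ|_S$ both equal the vector bundle $\cA|_S[\hbar^{-1}]$, placed in degree $2g+2N$. The claims follow.
\end{proof}

\section{Colliding the blowup points}\label{CollisionSec}

Consider the smooth family
\[
\cN=\mu^{-1}(T)\longrightarrow T .
\]
Its fibre over $t$ is a $G_t$-torsor over $\J_t$. The group $\fW$ acts on $\cN$ by permuting basis vectors, covering its action on $T$. Let $\Phi=\cG(\cN^\circ,W)$. Let $\delta=\prod(t_s-t_{s'})$, the product over all pairs of sources and all pairs of sinks. Thus $\delta\ne0$ exactly on the regular locus.

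By (A2), integration over the fibres of these torsors gives
\begin{align}
&\textstyle\int_L\colon\Phi|_S\to\cG(\J^\circ,W),\quad\text{an isomorphism for }\hbar\neq0,\label{Special}\\
&\Phi[\hbar^{-1},\delta^{-1}]\cong\cA[\hbar^{-1},\delta^{-1}].\label{Generic}
\end{align}
For the second isomorphism we also used Proposition \ref{Acyclic}.

\begin{lem}\label{Omega}
There is a nowhere vanishing relative volume form $\omega$ on $\cN/T$ with the following properties.
\begin{enumerate}
\item[$(i)$] The class $\phi=[\delta\omega]\in\Phi$ corresponds to $[\Omega_\TT]$ under \eqref{Generic}.
\item[$(ii)$] For $q\in S$, the form $\omega|_{\cN_q}$ is $L$-invariant. So $\int_L\omega$ is a nowhere vanishing relative volume form on $\J/S$.
\item[$(iii)$] The form $\omega$ is $\fW$-invariant. So $\phi$ is anti-invariant.
\end{enumerate}
\end{lem}

\begin{proof}
On the $B$-torsor $\mu^{-1}(B\cap G_1)\to\hJ$, take the product of $\widehat\Omega$ with a Haar form of $B$. By Lemma \ref{Smooth}, the off-diagonal entries $\nu_{ss'}$ of $\mu$ cut out $\cN$ transversally, relative to $T$. Dividing by $\bigwedge d\nu_{ss'}$ gives a nowhere vanishing relative volume form $\omega$ on $\cN$.

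The infinitesimal conjugation of $t$ by an elementary matrix changes $\nu_{ss'}$ by $\pm(t_s-t_{s'})$. So, for regular $t$, the form $\delta\omega$ is the product of $\widehat\Omega$ with a Haar form of the diagonal torus $H\subset G$. After rescaling $\omega$, this proves $(i)$.

It also shows that $\omega$ is $H$-invariant on the regular fibres, and so everywhere. On $\cN_q$, divide $\omega$ by the product of the Liouville form and a Haar form of $L$. On each $L$-orbit the quotient is an invertible function, so it is a constant times a character of $L$. By $H$-invariance the character is trivial. This proves $(ii)$.

Let $w\in\fW$, and write $w^*\omega=\gamma\,\omega$. The function $\gamma$ is invertible and $H$-invariant. By Lemma \ref{Blowup}, over the regular locus it is a function of $t$ alone. There the annihilator of $\phi$ in the ring of differential operators is that of $[\Omega_\TT]$, so it is stable under $w$. Hence $\phi$ and $w^*\phi=\pm\gamma\phi$ have the same annihilator.

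So multiplication by $\gamma$ preserves the space of local solutions of this annihilator. That space is finite dimensional and nonzero, so it contains an eigenvector. Therefore $\gamma$ is constant. Since $\fW\subset L$, part $(ii)$ gives $\gamma=1$.
\end{proof}

Let $\cD$ be the ring of differential operators on $T\times\C^*$. Recall that $[\Omega_\TT]$ generates $\cA[\hbar^{-1}]$ over $\cD$. For a point $o=(q,\hbar)$ of $S\times\C^*$, a subscript $o$ denotes the fibre at $o$.

\begin{prop}\label{Limit}
The rule $P[\Omega_\TT]\mapsto P\phi$, for $P\in\cD$, induces a well defined linear map $\cA_o\to\Phi_o$. Its restriction to $\cA_o^{\mathrm{sgn}}$ is surjective.
\end{prop}

\begin{proof}
Let $\widehat\OO$ be the completed local ring of $T\times\C^*$ at $o$. For any $\cD$-module, evaluation at $o$ identifies its $\cD$-linear maps to $\widehat\OO$ with the linear forms on its fibre at $o$. So a linear form $\lambda$ on $\Phi_o$ extends uniquely to a $\cD$-linear map
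\[
\varphi_\lambda\colon\Phi[\hbar^{-1}]\to\widehat\OO .
\]

Suppose that $P[\Omega_\TT]=0$. By \eqref{Generic}, the class $P\phi$ is killed by a power of $\delta$. Since $\widehat\OO$ is a domain, $\varphi_\lambda(P\phi)=0$. So $P[\Omega_\TT]\mapsto\varphi_\lambda(P\phi)$ is a well defined $\cD$-linear map. Its value at $o$ is $\lambda(P\phi)$, which therefore depends only on the image of $P[\Omega_\TT]$ in $\cA_o$. This holds for all $\lambda$, so our map is well defined.

Suppose that $\lambda$ vanishes on its image. Then all derivatives of $\varphi_\lambda(\phi)$ vanish at $o$, so $\varphi_\lambda(\phi)=0$. By \eqref{Generic}, every element of $\Phi[\hbar^{-1}]$ lies in $\cD\phi$ after multiplication by a power of $\delta$. Using again that $\widehat\OO$ is a domain, we get $\varphi_\lambda=0$. So $\lambda=0$, and the map is surjective.

Finally, $\fW$ acts trivially on $\Phi_o$, because it acts on $\cN_q$ through the connected group $L$. Since $\phi$ is anti-invariant, the map factors through the projection to $\cA_o^{\mathrm{sgn}}$.
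\end{proof}

\section{Completion of the proofs}\label{CompletionSec}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Part $(ii)$ was proved in Corollary \ref{Bundle}. Write $\cG=\cG(\J^\circ,W)$ and $\chi=\chi(\M)$. Replacing $W$ with $W-c$ subtracts $d(c/\hbar)$ from the connection. So, by Proposition \ref{Aside}, it is enough to find an isomorphism $\cQ\cong\cG$ which sends $\Delta(\hat u)[\Omega_\TT]$ to the class of a volume form.

\emph{The map.} Define
\[
\Psi\colon\cA|_S\to\cG[\hbar^{-1}],\qquad \Psi(P[\Omega_\TT])=\hbar^{-N}\int_L(P\phi)|_S .
\]
This is well defined on each fibre, by Proposition \ref{Limit}. The target is a vector bundle by Corollary \ref{Bundle}, so $\Psi$ is well defined. By construction, its restriction to $\cQ$ is compatible with the connections.

Let $\cD_\hbar$ be the algebra generated by $\OO_T[\hbar]$ and the operators $\hbar\nabla_\xi$. It preserves $\Phi$, and $\cA=\cD_\hbar[\Omega_\TT]$. Let $I$ be the ideal of the closure of $S$ in $T$. Then
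\[
\delta\in I^N,\qquad \cD_\hbar I^N\subset I\cD_\hbar+\hbar^N\cD_\hbar .
\]
So $\Psi$ takes values in the image of $\cG$. By Proposition \ref{Crit} and (A3), $\cG$ has no $\hbar$-torsion. We obtain a map $\Psi\colon\cQ\to\cG$.

The operator $\Delta(\hat u)$ has order $N$. Hence
\[
\Psi\big(\Delta(\hat u)[\Omega_\TT]\big)=[\Omega],\qquad\text{where}\quad\Omega=(\Delta(\partial)\delta)|_S\cdot\int_L\omega .
\]
Near $S$, the function $\delta$ is a unit times $\Delta(\log t)$, and $\Delta(\partial)\Delta(\log t)$ is a nonzero constant. So $\Omega$ is nowhere vanishing, by Lemma \ref{Omega} $(ii)$. By Lemma \ref{Blowup}, it is a constant multiple of the Liouville form on each fibre.

\emph{The locus $\hbar\neq0$.} By Proposition \ref{Limit} and \eqref{Special}, the map $\Psi$ is surjective on each fibre over $S\times\C^*$. Together with Proposition \ref{Crit} and (A3), this gives
\[
\chi\ \leq\ \operatorname{length}R_q\ \leq\ \operatorname{rank}\cG[\hbar^{-1}]\ \leq\ \operatorname{rank}\cQ=\chi .
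\]
So these are all equalities, and $\Psi$ is an isomorphism after inverting $\hbar$.

\emph{The locus $\hbar=0$.} Fix $q$, and complete at $\hbar=0$. Then $\Psi_q$ is a map between free $\C[[\hbar]]$-modules of rank $\chi$. It is injective, since the localisation of $\cG_q$ at $\hbar=0$ is already free of rank $\chi$, by (A3). The order of vanishing of $\det\Psi_q$ is the difference between the residues of $\nabla_\hbar$ on the two determinant lines.

For $\cQ_q$ this residue is the trace of $\Gr$ on $H^*(\M)$, which is $g\chi$ by Poincar\'e duality. For $\cG_q$ it is $g\chi$ by (A3). So $\Psi_q$ is an isomorphism modulo $\hbar$.

The $\OO_S$-module $\cG/\hbar\cG$ is coherent by Proposition \ref{Crit}, and $\cQ/\hbar\cQ$ is free. Since $S$ is reduced, it follows that $\Psi$ is an isomorphism modulo $\hbar$. The cokernel of $\Psi$ is $\hbar$-power torsion. It has no element killed by $\hbar$, since $\Psi$ is injective modulo $\hbar$ and $\cG$ has no $\hbar$-torsion. So the cokernel vanishes, and $\Psi$ is an isomorphism.
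\end{proof}

\begin{proof}[Proof of Corollary \ref{MainCor}]
The first two claims in $(i)$ were proved in Proposition \ref{Crit} and just above. Modulo $\hbar$, the operator $-\hbar^2\nabla_\hbar$ is $c_1(\M)\star$ on one side of Theorem \ref{MainThm}, and multiplication by $W-c$ on $\OO(R_q)$ on the other. This proves $(i)$.

For $(ii)$, multiply the classes in $H^{2m}(\M)$ by $\hbar^{-m}$. In this basis, $\nabla_\hbar$ has a simple pole at $\hbar=\infty$, whose residue is cup product with $\pm c_1(\M)$. This is nilpotent, so the monodromy is conjugate to $\exp(\pm2\pi{\rm i}\,c_1(\M)\cup)$. Since $c_1(\M)$ is ample, the claim follows from the hard Lefschetz theorem.

For $(iii)$, fix $\hbar$. By \eqref{ES} and Poincar\'e duality on $X$, the flat linear forms on $\cQ$ are the maps $m\mapsto\int_X\alpha\Delta\,t^{u/\hbar}\,\sS_X(m)$, for $\alpha\in\C[u]^\fW$. Their values at $\Delta(\hat u)[\Omega_\TT]$ are the series \eqref{JKSeries}. By (A1), the flat linear forms on $\cG$ are given by integration over rapid decay cycles. Now apply $\Psi$.
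\end{proof}

\appendix

\section{Twisted de Rham cohomology}\label{App}

Let $Z$ be a smooth quasi-projective variety of dimension $m$, with a function $W$. We write $H^*(Z,W)$ for the hypercohomology of $(\Omega^\bullet_Z,d+dW\wedge)$.

For a smooth family over $S$, the groups $H^*(Z_q,W/\hbar)$ are the cohomology of the derived fibres of the \emph{Gauss-Manin complex}. This is the direct image on $S\times\C^*$ of the $\cD$-module $\OO e^{W/\hbar}$, and it is holonomic. A morphism of holonomic complexes is an isomorphism if it is so on all derived fibres \cite{htt}. We use the following standard facts.

\smallskip
\noindent(A1) For $\lambda\ll0$, there is a natural isomorphism
\[
H^j(Z,W)\cong H^j(Z,\{\operatorname{Re}W<\lambda\}),
\]
given by integration over rapid decay cycles \cite{hr,hien}. By Poincar\'e duality, the right hand side is dual to $H^{2m-j}_c(\{\operatorname{Re}W\geq\lambda\})$. So removing a closed subvariety $\Sigma$ does not change $H^*(Z,W)$, provided that $H_c^*(\Sigma\cap\{\operatorname{Re}W\geq\lambda\})=0$.

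\smallskip
\noindent(A2) Let $P\to Z$ be a torsor under a product $L$ of general linear groups. Integration over the orbits of a maximal compact subgroup defines a map $\int_L$ of twisted de Rham complexes, which lowers the degree by $\dim L$. In families, it commutes with the Gauss-Manin connection.

If $Z$ is affine, then $\int_L$ gives an isomorphism $H^{m+\dim L}(P,W)\cong H^m(Z,W)$. This follows from the Leray spectral sequence, because the top nonzero cohomology of $L$ is $H^{\dim L}(L)=\C$.

\smallskip
\noindent(A3) Let $Z$ be affine, and suppose that the critical scheme of $W$ is finite, of length $\ell$. Then the Koszul complex of $dW$ is exact below degree $m$. So $\cG=\cG(Z,W)$ has no $\hbar$-torsion, and $\cG/\hbar\cG$ is the restriction of $\Omega^m$ to the critical scheme. Both statements also hold in families.

Lifts of a basis of $\cG/\hbar\cG$ are linearly independent, so the generic rank of $\cG$ is at least $\ell$. If equality holds, they form a basis of the localisation at $\hbar=0$.

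The $\hbar$-adic completion of $\cG$ is free of rank $\ell$. It is the direct sum of the completed Brieskorn lattices of the critical points. The residue of $\nabla_\hbar$ on its determinant is $\ell m/2$. This is the Laplace transform of Varchenko's theorem on the determinant of the period matrix \cite[Section 12]{agv}.

\end{document}
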